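\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\p}{\mathsf p}
\renewcommand{\d}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Essential conformal flows on closed Lorentzian four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed smooth Lorentzian four-manifold is conformally flat as soon as it carries an essential conformal vector field that is not everywhere lightlike. Apart from lightlike fields, this establishes the Lorentzian Lichnerowicz conjecture for conformal vector fields in dimension four. Neither analyticity nor homogeneity is assumed. The main step shows that the curved part of a counterexample would consist of plane waves. Their wave fronts turn out to be compact and to fill the manifold, which yields an invariant metric.
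\end{abstract}

\tableofcontents

\section{Introduction}

A group of conformal transformations is \emph{essential} if it preserves no metric in the conformal class. By the theorem of Ferrand and Obata \cite{Fer,Oba}, the round sphere is the only closed Riemannian manifold with an essential conformal group. In Lorentzian signature there are infinitely many topological types of closed essential manifolds \cite{Fr05}, but all known examples are conformally flat. The \emph{Lorentzian Lichnerowicz conjecture}, which goes back to \cite{DG}, predicts that this is always so in dimension at least $3$. Its version for one-parameter groups is \cite[Conjecture~2]{DFMPZ}. In higher signature the statement is false \cite{Fr15}.

The published results rely on analyticity, on homogeneity, or on a large group. For real-analytic metrics, Frances and Melnick \cite{FM} treat the identity component in dimension three, and Melnick and Pecastaing \cite{MP} treat simply connected manifolds. Dumitrescu, Frances, Melnick, Pecastaing and Zeghib \cite{DFMPZ} show that a conformal vector field on a closed analytic manifold that is not conformally flat is \emph{locally} inessential. Pecastaing \cite{Pe1,Pe2} obtains conformal flatness, globally or on an open set, for smooth metrics with suitable non-abelian conformal groups. In the homogeneous setting, Alekseevsky and Galaev \cite{AG}, and then Leistner, Mehidi and Zeghib \cite{LMZ}, show that the curved essential models are plane waves, and Mehidi \cite{Me} treats their compact quotients. In this article we consider a single vector field on a manifold that is merely smooth.

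\begin{theorem}\label{main}
Let $(M,g)$ be a closed connected Lorentzian four-manifold of class $C^\infty$, and let $X$ be a conformal vector field such that $g(X,X)$ does not vanish identically. Then at least one of the following holds:
\begin{enumerate}
\item $X$ is a Killing field of a smooth metric in the conformal class of $g$;
\item $(M,g)$ is conformally flat.
\end{enumerate}
\end{theorem}

The theorem falls short of the full conjecture. It does not cover everywhere lightlike fields, higher dimensions, or essential groups without an essential one-parameter subgroup. It has the following immediate consequence.

\begin{corollary}
Let $(M,g)$ and $X$ be as in Theorem~\ref{main}, with $(M,g)$ not conformally flat. Then the flow of $X$ preserves a smooth volume and has no wandering point. At each of its zeros, $X$ is linearizable and has no conformal distortion.
\end{corollary}

Without analyticity, local Killing fields need not extend and conformal flatness need not propagate. The Weyl tensor may also decay along an orbit faster than any power of the distortion, which defeats weight arguments. Most of our work concerns this last phenomenon.

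We argue by contradiction. In Section~\ref{nilsec} we show that the Weyl tensor is everywhere of Petrov type III, N or O. In Section~\ref{dynsec} we construct a foliation by lightlike hypersurfaces on the curved part. For this we use holonomy sequences in the manner of Frances \cite{Fr12}; the foliation is a conformal relative of those of Zeghib \cite{Ze99}, and of the pp-wave structures found in \cite{MP,DFMPZ}. In Sections~\ref{rotsec} and~\ref{pwsec} we show that, where orbits wander, this foliation is that of a plane wave. Thus the conclusion of \cite{LMZ} reappears, with compactness in place of homogeneity. The new tools are a volume estimate that forces lightlike geodesics to recur, and a holonomy argument along a single orbit. In Section~\ref{proofsec} we propagate compact wave fronts through the flat part, using Haefliger's argument on compact leaves \cite{Ha}.

\section{Terminology and tools}\label{termsec}

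From now on $(M,g)$ and $X$ contradict Theorem~\ref{main}. An invariant metric on a finite normal cover can be averaged over the deck group, so we may assume that $M$ is oriented and time-oriented. We write $\varphi^s$ for the flow, $(\varphi^s)^*g=\lambda_s^2g$, and
\[
q=g(X,X),\qquad \omega=|q|^{1/2},\qquad g_0=\omega^{-2}g\ \text{ on }\{q\neq0\}.
\]
The metric $g_0$ is invariant and $\lambda_s=(\omega\circ\varphi^s)/\omega$. Since $X$ is essential, $q$ has a zero.

Norms $|\cdot|$, lengths and completeness refer to fixed auxiliary Riemannian metrics. We write $a\lesssim b$ if $a\le Cb$ for a uniform constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The orbits of a fixed future timelike vector field are called \emph{vertical}. We pass to subsequences without comment.

\subsection{Tractors}
We use the standard tractor bundle $\T$, see \cite{BEG,Cap}. It has a metric $\ip\cdot\cdot$ of signature $(2,4)$, a metric connection $\nabla$ with curvature $\Omega$, and a null section $\p$ determined by $g$. The map $\xi\mapsto\nabla_\xi\p$ identifies $TM$ isometrically with $\p^\perp/\p$. One has $\Omega\p=0$, and $\Omega$ induces the Weyl tensor $W$ on $\p^\perp/\p$.

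The flow lifts to isometries $T_s(z):\T_z\to\T_{\varphi^sz}$ that preserve $\nabla$, and $T_s\p=\lambda_s^{-1}\p$. A local conformal vector field $Y$ determines a nowhere vanishing skew endomorphism $A_Y$ of $\T$, with $A_Y\p\equiv\nabla_Y\p$ modulo $\p$ and $\nabla A_Y=\pm\Omega(\cdot,Y)$. In particular
\begin{equation}\label{harnack}
|\nabla A_Y|\lesssim|A_Y|.
\end{equation}
Put $A=A_X$. Then $q=\ip{A\p}{A\p}$, and $T_s$ is parallel transport along the orbit composed with $\exp(\pm sA)$. It commutes with $A$. In the splitting given by an invariant metric or Weyl connection, $T_s$ consists of $\lambda_s^{-1}D\varphi^s$ and the scalars $\lambda_s^{\pm1}$.

The conformal group acts freely and properly on the Cartan bundle \cite{Ko}, and a relatively compact flow is inessential. Hence
\begin{equation}\label{proper}
\|T_s(z)\|\to\infty\quad\text{as }|s|\to\infty,\text{ uniformly in }z\in M.
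\end{equation}
So the flow is proper on any invariant open set with an invariant frame.

\begin{lemma}\label{stab}
Let $z$ be a recurrent point of an invariant open set with an invariant metric in the conformal class. Then any finite family of invariant tensor fields has a non-compact stabilizer in $\mathrm O(T_zM)$.
\end{lemma}
\begin{proof}
Along the returns, $D\varphi^s$ is unbounded by \eqref{proper} and asymptotically fixes the tensors. Orbits of algebraic groups are locally closed, so the stabilizer is unbounded.
\end{proof}

Transporting $\p$ back along a curve from $z$ \emph{develops} the curve into the space of null lines of $\T_z$. As $M$ is compact, every short curve from $\R\p$ in that space is a development, and a curve with short development is short. The development of $\varphi^s\circ c$ is the image under $T_s$ of that of $c$.

\subsection{The Weyl tensor}
We use the Petrov types and the components $\Psi_0,\dots,\Psi_4$, see \cite{ES}. We call $W$ \emph{nilpotent} if it has type III, N or O, that is, if its scalar invariants $I$ and $J$ vanish. A nonzero nilpotent $W$ has a null line $\ell$ for which $\Psi_0=\Psi_1=\Psi_2=0$, and it has type N when also $\Psi_3=0$. If the components are taken with respect to $g_0$ and a covector $\theta$ with kernel $\ell^\perp$, then
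\begin{equation}\label{size}
|W|\gtrsim|\Psi_3|\,|\theta|/\omega,\qquad\text{and}\qquad|W|\asymp|\Psi_4|\,|\theta|^2\ \text{ in type N}.
\end{equation}
In type N, the condition $|\Psi_4|=1$ and the time orientation define a conformally invariant one-form $\theta$.

For a null vector $\xi$, the norm $|\Psi_0(\xi)|$ of $W(\cdot,\xi)\xi$ on $\xi^\perp/\xi$ is conformally invariant. Hence $|\Psi_0(\xi)|\lesssim|D\varphi^s\xi|^2$. Since $W=0$ at a point where all $\Psi_0(\xi)$ vanish,
\begin{equation}\label{contr}
z_k\to z\ \text{ and }\ D\varphi^{s_k}(z_k)\to0\quad\text{imply}\quad W(z)=0.
\end{equation}

\section{Reduction to a nilpotent Weyl tensor}\label{nilsec}

\begin{proposition}\label{nil}
The Weyl tensor is nilpotent everywhere.
\end{proposition}

\begin{proof}
Suppose that $\mathcal I=|I|^6+|J|^4$ does not vanish identically.

\emph{Step 1: an Anosov hypersurface.} On $\{\mathcal I>0\}$ the metric $\mathcal I^{1/12}g$ is invariant and has finite volume, so recurrent points are dense. By Lemma~\ref{stab}, $W$ has type D there, and all invariant vector fields are orthogonal to its Lorentzian principal plane. Hence $X$ is spacelike on a dense subset, and the smooth invariant function $q^{12}\mathcal I$ is not constant.

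Let $\Sigma$ be a component of a regular level of this function with positive value. It is a closed timelike hypersurface in $\{q>0\}$, with an invariant splitting $T\Sigma=E^+\oplus E^-\oplus\R X$ in which $E^\pm$ are null. By \eqref{proper}, the logarithm of the stretch on $E^+$ tends uniformly to infinity in absolute value. For large $s$ it therefore has constant sign. So the flow on $\Sigma$ is Anosov, as in \cite{Ze96}. It preserves a volume, hence is transitive. Its closed orbits have unbounded least periods, and their stable and unstable manifolds are dense.

Let $\Phi:\mathcal D\to\{q>0\}$ be the normal exponential map of $\Sigma$ for $g_0$, on its maximal open domain $\mathcal D\subset\Sigma\times\R$. The slices $\mathcal D_r$ are open and invariant. By invariance and transitivity,
\begin{equation}\label{model}
\Phi^*g_0=\d r^2+g_0(X,\cdot)^2+w(r)\,g_0|_{E^+\oplus E^-},
\end{equation}
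and the spectrum of $A$ at $\Phi(z,r)$ depends only on $r$.

\emph{Step 2: closed orbits.} Let $c$ be a closed orbit of least period $S$. Along $c$, the map $T_S$ is a boost that fixes $\p$. Consider the fixed points of $\varphi^S$ at which $T_S$ fixes $\p$ and is conjugate to this boost. They form a closed set. Near each of them $\varphi^S$ is linear in normal coordinates of the Cartan connection. So the component $N_c$ through $c$ is a closed oriented spacelike surface. It contains the normal geodesics from $c$, and $X$ generates on it a circle action of period $S$. These geodesics are therefore defined for all $r$.

If $X$ vanishes somewhere on $N_c$, then a normal geodesic from $c$ tends to a zero as $r\to+\infty$ or as $r\to-\infty$. There $A$ has the imaginary eigenvalues $\pm2\pi i/S$. The spectrum depends only on $r$, so this happens for at most two values of $S$. We fix $c$ such that $X$ has no zero on $N_c$. For some $r_0>0$ its normal geodesics then return to $c$ at time $r_0$, with the same normal. Since $\mathcal D$ is open and invariant, it contains $(W^s(c)\cup W^u(c))\times\R$.

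We claim that $w$ has no zero. If $w(r)=0$, then along $c$ the differential of $\Phi(\cdot,r)$ kills $E^+$ or $E^-$. By equivariance, $\Phi(\cdot,r)$ is then constant on the corresponding strong manifolds of $c$. By density it maps $\mathcal D_r$ into one closed orbit. Now $\partial_r\Phi$ is injective and equivariant on $\mathcal D_r$, and a vector that is recurrent under a boost is fixed. So a dense orbit in $\mathcal D_r$ would be periodic, which is absurd. Thus \eqref{model} is a smooth metric on $\Sigma\times\R$.

\emph{Step 3: $\mathcal D=\Sigma\times\R$.} Otherwise let $(z_0,r_1)$, say with $r_1>0$, be a point of the complement with $r_1$ minimal. Near $z_0$ choose flow-invariant functions $a,b$ that define the two weak foliations, with $\d a+\d b$ timelike. Fix $\kappa>0$ so small that $\psi=a+b+\kappa r$ has timelike differential for $0\le r\le r_1+1$. Choose a transverse rectangle around $z_0$, with sides in $W^s(c)\cup W^u(c)$, on which $a+b$ varies by less than $\kappa$. On the complement of $\mathcal D$ over this rectangle, $\psi$ attains its minimum at an interior point $m=(z,r)$. So $\{\psi<\psi(m)\}\subset\mathcal D$ near $m$.

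Let $m_i=(z,r_i)$ with $r_i\uparrow r$, and let $S_i$ be the map of tractor spaces induced by $\Phi$ at $m_i$. If the $S_i$ had a bounded subsequence, the normal geodesic would extend. So $\|S_i\|\to\infty$.

Consider the null segments from $m_i$, of a small fixed length, along which $\psi$ decreases. Their endpoints stay in a compact subset of $\mathcal D$. If some sequence of them had images of bounded length, parallel transport would bound $S_i$. So the null segments of a fixed small length from $\Phi(m_i)$, in one half of the cone, pull back to segments whose length tends to $0$. Along them $\p$ pulls back to $\omega\p$, which is bounded. Their developments span $\p^\perp$. Therefore $S_i^{-1}$ is bounded on $\p^\perp$ and maps it, in the limit, into $\R\p$. This is impossible for isometries, because $\p^\perp$ contains non-null vectors.

\emph{Step 4.} The map $\Phi(\cdot,r_0)$ preserves $W^s(c)$, hence maps $\Sigma$ onto $\Sigma$. So the open set $\Phi(\Sigma\times\R)$ equals the compact set $\Phi(\Sigma\times[0,r_0])$. Then $q>0$ on $M$, a contradiction.
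\end{proof}

\section{Recurrent points and wandering points}\label{dynsec}

Put $U=\{W\ne0\}$ and $U'=U\cap\{q\neq0\}$.

\begin{lemma}\label{nonempty}
The set $U'$ is not empty.
\end{lemma}
\begin{proof}
Otherwise $q\not\equiv0$ on some component $O$ of $M\smallsetminus\overline U$. On $O$ the field $A$ is parallel, so $q\ne0$ on a dense subset. Some null geodesic runs from $O$ to $\overline U$. After a perturbation it runs from a point where $q\neq0$ to a point of $U$. Until it leaves $O$, the function $q$ is, up to a smooth positive factor, a quadratic polynomial in a projective parameter. But $q$ vanishes to infinite order on $\overline U$.
\end{proof}

By Baire's theorem, every open subset of $U'$ contains an open set that either wanders or has dense recurrent points. We study the two cases in turn. We say that $g_0$ is a \emph{plane wave} on an open set if $X\perp\ell$ and locally
\[
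g_0=2\,\d u\,\d v+\mathbf x^\top Q(u)\mathbf x\;\d u^2+\d\mathbf x^\top\d\mathbf x .
\]

\subsection{Recurrent points}

\begin{lemma}\label{rec}
On an open subset of $U'$ with dense recurrent points, $W$ has type N, $q>0$, $X\perp\ell$, and $A$ has eigenvalues $0,\pm i\tau$, where $\tau$ is locally constant. If $\tau=0$, then $g_0$ is a plane wave. If $\tau\ne0$, then $\theta$ is dual to a Killing field of $g_0$, and $\nabla\theta=\tau\,\theta\wedge e^\flat$ for a unit vector $e$ orthogonal to $X$ and $\ell$.
\end{lemma}
\begin{proof}
We use the metric $g_0$. By Lemma~\ref{stab}, $W$ has type N and $X$ is fixed by a null rotation about $\ell$. So $X$ is spacelike and orthogonal to $\ell$. Moreover, all invariant tensors are fixed by the null rotation $B=\theta\wedge e^\flat$. Since $\nabla_XX=0$, this gives $\nabla X\in\R B$, and then
\[
\nabla\theta=\tau\,\theta\wedge e^\flat+h\,\theta\otimes\theta
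\]
with invariant functions $\tau$ and $h$. The differential of any invariant function is an invariant multiple of $\theta$. Where $\tau\ne0$ we have $\d\theta\neq0$, so all invariant functions are locally constant there. Hence $\tau$ is locally constant.

Complete $\theta^\sharp,e,X$ to a frame by a null vector $n$. The Ricci identity gives $R(e,n,\theta^\sharp,n)=\pm2h\tau$, and this component vanishes because $B\cdot R=0$. So $h\tau=0$. It also shows that the plane spanned by $\theta^\sharp$ and $n$ has curvature $-\tau^2$.

The leaves of $\theta$ are totally geodesic. Their quotients by $\ell$ are surfaces with a unit Killing field, hence flat. As $W$ has type N, the $B$-invariant Schouten tensor satisfies $P(X,X)=\tau^2/2$. This gives the eigenvalues of $A$.

If $\tau=0$, then $\d h\wedge\theta=0$, so $\ell$ is locally spanned by a parallel field. Since $\Psi_3=0$, the only curvature components are $R(n,\cdot,n,\cdot)$ on $\ell^\perp/\ell$. They are invariant functions, hence constant on the leaves. So $g_0$ is a plane wave.
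\end{proof}

\subsection{Collapsing sequences}
A \emph{Witt frame} of $\T_z$ is a basis
\[
(f_2,f_1,e_1,e_2,f_{-1},f_{-2})
\]
whose only nonzero products are $\ip{f_i}{f_{-i}}=\ip{e_i}{e_i}=1$. Suppose that $z_k\to z$, and that in bounded Witt frames at $z_k$ and $\varphi^{s_k}z_k$ we have $\p\in\R f_1$ and
\begin{equation}\label{diag}
T_{s_k}=\operatorname{diag}(e^{\alpha},e^{\beta},1,1,e^{-\beta},e^{-\alpha}),\qquad\alpha\ge\beta\to\infty .
\end{equation}
We then call the limits $E=\R f_{-2}$ and $\Pi=\langle f_{-1},f_{-2}\rangle$ a \emph{collapsing pair} at $z$.

\begin{lemma}\label{collapse}
\begin{enumerate}
\item If $z\in U$ and $\lambda_{s_k}(z)\to0$, there are collapsing pairs at points arbitrarily close to $z$.
\item A collapsing pair remains collapsing under parallel transport along any curve on which $\p\perp E$ and $\p\notin\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c_j$ be the coordinate of $\p$ along $f_j$, and let $c_0$ be its part in $\langle e_1,e_2\rangle$. Suppose that $T$ has the form \eqref{diag}, that $c_2=0$ and that $|c_1|\gtrsim1$. Then $\p$ is a multiple of $nf_1$ for a bounded $n$ in the group generated by $f_{-1}\wedge e_i$ and $f_{-1}\wedge f_{-2}$. Since $TnT^{-1}\to1$, we can change the frames so that $\p\in\R f_1$. Moreover, $T$ shrinks every compact curve in $\{c_2=0,\ c_1\neq0\}$ to length $O(e^{-\beta})$. This proves (2).

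For (1), the Cartan decomposition makes $T=T_{s_k}(z)$ diagonal with $\alpha\ge\beta\ge0$, and $|T\p|\to\infty$. We move the base point along short curves whose developments have short images under $T$. Such moves keep the frames bounded at both ends.

If $\alpha-\beta$ is bounded, we may assume that $\alpha=\beta$ and, after a rotation, that $c_2=0$. Let $\alpha-\beta\to\infty$, and suppose first that the direction of $T\p$ tends to $f_2$. If the direction of $\p$ tends to $f_{-2}$, move to $\p\pm t(f_{-1}-c_1c_{-2}^{-1}f_2)$, with $t$ small and fixed and with the sign for which $|c_2|$ does not decrease. Next move to $\p+t\eta$, where $\eta\perp\p$ is null and has an $f_2$-coordinate bounded below and of the sign of $c_2$. During both moves the direction of $T\p$ stays close to $f_2$. At the end $|c_2|\gtrsim1$, so $D\varphi^{s_k}\to0$ there. Letting $t\to0$ in \eqref{contr} gives $W(z)=0$, a contradiction.

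Hence $|c_2|e^\alpha\lesssim|c_1|e^\beta$. The change of frame that replaces $f_1$ by $f_1+c_2c_1^{-1}f_2$ is bounded at both ends and achieves $c_2=0$. In all cases $|c_1|e^\beta\to\infty$, so $\beta\to\infty$.

If the direction of $\p$ tends to $f_{-2}$, move a small fixed distance away from $f_{-2}$ along the null line through $\p$. This changes $T\p$ negligibly. If now $c_1\to0$, then $|c_{-1}|\asymp1$. Apply $\exp(t\,f_1\wedge e)$, where the unit vector $e\in\langle e_1,e_2\rangle$ is chosen so that $|c_0|$ increases. Since $|c_1|=|c_0|^2/(2|c_{-1}|)$, we get $|c_1(t)|\asymp|c_1(0)|+t^2$. The image of this path has length $O(e^{-\beta}|c_1(0)|^{-1/2})$, which tends to $0$. At its end $|c_1|\gtrsim1$, as required.
\end{proof}

At a collapsing pair, let $n$ and $\ell$ be the tangent directions given by $f_2$ and $f_{-2}$. The derivative $D\varphi^{s_k}$ stretches $n$, $e_i$ and $\ell$ by $e^{\alpha-\beta}$, $e^{-\beta}$ and $e^{-\alpha-\beta}$. The invariant sections $\Omega$ and $A$ are bounded on $M$, so their components that are expanded without bound must vanish. This gives the following.
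\begin{itemize}
\item[(a)] $\Psi_0=\Psi_1=\Psi_2=0$ with respect to $\ell$. If $\alpha-\beta$ is bounded, then $\Psi_3=0$.
\item[(b)] For $\xi,\eta\perp\ell$, we have $\Omega(\xi,\eta)\in E\wedge E^\perp$ and $\Omega(n,\xi)E\subset E$.
\item[(c)] $A\Pi\subset\Pi$. If $X\not\perp\ell$, then $\alpha-\beta$ is bounded. If $X\perp\ell$, then $AE\subset E$.
\end{itemize}

\subsection{The foliation on a wandering set}\label{folsec}
Let $U_0\subset U'$ be a small connected wandering open set of constant Petrov type. We shrink it freely. Its translates have finite total volume and $\partial_s\log\lambda_s$ is bounded. Hence
\begin{equation}\label{decay}
\lambda_s(z)\to0\quad\text{as }s\to\pm\infty,\qquad\text{for almost every }z\in U_0 .
\end{equation}
So collapsing pairs are dense in $U_0$.

By (a) and Lemma~\ref{collapse}(2), at such a pair the line $\ell$ is given by the parallel transport of $E$ along curves orthogonal to $\ell$. Therefore $\ell^\perp$ is tangent to a foliation of $U_0$ by umbilic lightlike hypersurfaces, the \emph{leaves}. The line $E$ is determined by $\ell$ and the mean curvature, so it is smooth, and it is parallel along the leaves. The null geodesics in a leaf are its \emph{generators}, and a point where $\p\in E$ is a \emph{vertex}. By Lemma~\ref{collapse}(2) and (b), a leaf with a collapsing pair extends as long as $\p\notin\Pi$. The other leaves are limits of these.

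\begin{lemma}\label{tangent}
On $U_0$ we have $X\perp\ell$, and hence $q>0$.
\end{lemma}
\begin{proof}
Otherwise we may assume, by (a) and (c), that $W$ has type N and $|\theta(X)|\gtrsim1$ on the flow saturation $\mathcal C$ of $U_0$. There $|W|\gtrsim1$, so $\theta$ has bounded derivatives. The invariant splitting $\R X\oplus\langle X,\ell\rangle^\perp\oplus\ell$ has bounded angles, and $D\varphi^s$ stretches its summands by about $1$, $\lambda_s$ and $\lambda_s^2$.

Changing a Weyl connection by a one-form $\Upsilon$ changes $\nabla\theta$ by $\pm(\Upsilon\otimes\theta+\theta\otimes\Upsilon-g(\Upsilon,\theta)g)$. So there is a unique Weyl connection for which $\nabla_X\theta$ vanishes on $X$ and on $\langle X,\ell\rangle^\perp$, and $\nabla\theta$ has trace zero on $\langle X,\ell\rangle^\perp$. It is invariant and bounded. Thus $\|T_s\|\asymp\max(\lambda_s,\lambda_s^{-1})$ on $\mathcal C$. By \eqref{proper} and connectedness, $\lambda_s$ tends uniformly to $0$ or to $\infty$ on $\mathcal C$ as $s\to+\infty$. But $\varphi^s\mathcal C=\mathcal C$ has finite positive volume.
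\end{proof}

By (b), $E$ has parallel sections along the leaves, and the bundle $E^\perp/E$, of signature $(1,3)$, is flat along them. The projection of $\p$ develops the space of generators of a leaf into the sphere of null lines of $E^\perp/E$. There $X$ acts as the M\"obius field of the parallel endomorphism $A_0$ induced by $A$, and $A_0\neq0$ because $q>0$.

Choose a function $u$ defining the foliation, and a section of $E$, also written $E$, that is parallel along the leaves. Then $\nabla E\equiv\delta\otimes\d u$ modulo $E$, where $\delta\in E^\perp/E$ is parallel along the leaves by (b). Differentiating $\ip E\p=0$ and $AE=\mu E$ gives
\begin{equation}\label{delta}
\d u=-\ip E{\nabla\p}/\ip\delta\p,\qquad A_0\delta=\mu\delta .
\end{equation}

For the metric $\bar g=\ip\delta\p^{-2}g$ the line $\ell$ is parallel, and the leaves modulo $\ell$ have constant curvature $-\ip\delta\delta$. In Walker coordinates,
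\begin{equation}\label{walker}
\bar g=2\,\d u\,(\d v+a_u+H\,\d u)+h_u,
\end{equation}
where the one-form $a_u$ and the metric $h_u$ on the surface of generators do not depend on $v$. The condition $\Psi_2=0$ says that $H_{vv}$ is a fixed nonzero multiple of $\ip\delta\delta$. It follows that $\Psi_3$ is independent of $v$ and that $\Psi_4$ is affine in $v$.

Let $\Psi$ be the first of $\Psi_3$, $\partial_v\Psi_4$, $\Psi_4$ that does not vanish identically. We may assume that it has no zero on $U_0$. Normalize $\theta=f\,\d u$ by requiring $|\Psi|=1$ for $g_0$. We call \emph{sheets} the surfaces swept out by $X$ and the generators. Then $f$ is constant on the sheets.

\section{Reduction to null rotations}\label{rotsec}

We keep the wandering set $U_0$. We may assume that $A_0$ is everywhere elliptic, everywhere loxodromic (boosts included), or everywhere a null rotation.

\begin{lemma}\label{pole}
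Suppose that $A_0$ is not elliptic, and let $w$ be a null eigenline of $A_0$ orthogonal to $\delta$. Then, on the sheets through $U_0$, the direction of $\p$ stays uniformly away from $E\oplus w$.
\end{lemma}
\begin{proof}
By continuity it suffices to treat sheets with a collapsing pair. In the sphere of generators, a sheet is a circle through $w$ or a spiral ending at $w$. In the second case the two poles are uniformly separated, because $A$ is bounded and its eigenvalues are constant on the sheet.

If $\p$ is close to $E\oplus w$, the sheet therefore contains a short path that tends to the generator $w$ and keeps a positive distance from the vertex. Along it, $\ip\delta\p\to0$ and $\omega\to0$. So $|\theta|\to\infty$ by \eqref{delta}. By \eqref{size}, $W$ or its derivative along the generators blows up at the endpoint, which is absurd.
\end{proof}

Suppose that $E$ is parallel along a family of leaves and that $\p$ stays away from $E$. Then small discs in these leaves are graphs with uniformly bounded derivatives, uniformly transverse to the vertical direction. We say that the leaves have \emph{uniform discs}. If moreover $\p$ stays away from $E\oplus w$, with $w$ null and parallel, then $\log|\ip w\p|$ has bounded derivatives on these discs.

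The next lemma is modelled on the theory of foliations without holonomy \cite{Sa}.

\begin{lemma}\label{closedform}
Let $\theta$ be a bounded, closed, nowhere vanishing null one-form on an open set $D\subset M$. Suppose that its leaves are complete and have uniform discs. Then every leaf is compact, or $D=M$.
\end{lemma}
\begin{proof}
Fix $\varepsilon$ much smaller than the radius of the discs. The vertical segments of length $\varepsilon$ in $D$ have $\theta$-measure at least some $m>0$. Indeed, in a convergent sequence of them, all late segments cross the leaves through the middle third of one fixed segment.

Let $L$ be a leaf. For some $r<m$, vertical segments of $\theta$-measure $r$ issue to both sides from a point of $L$. Slide them along $L$, keeping their endpoints on leaves. They never reach length $\varepsilon$, so they exist at every point of $L$. Their length is $\gtrsim r$, because $\theta$ is bounded. Hence $\overline L$ is a compact subset of $D$.

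The set of signed $\theta$-distances in $(-r,r)$ at which these segments meet $L$ does not depend on the base point. It is therefore closed under those sums and differences that lie in $(-r,r)$. If it is discrete, $L$ is compact. Otherwise it is dense, so $\overline L$ is open and equals $M$.
\end{proof}

\begin{proposition}\label{rot}
On $U_0$ the endomorphism $A_0$ is a null rotation.
\end{proposition}
\begin{proof}
Take $z$ as in \eqref{decay}, and let $z_k=\varphi^{s_k}z\to z_\infty$ with $s_k\to\infty$. Then $q(z_\infty)=0$.

\emph{The elliptic case.} Here $\mu=0$ by \eqref{delta}. So $A=A'+E\wedge w$, where $A'$ is a rotation of a spacelike plane and $w\in\ker A_0$. At a point of the orbit closure or of a leaf where $X$ vanishes, $W$ is annihilated by $A'$, so it vanishes there. On the other hand, $W$ does not tend to $0$ when a generator reaches a vertex, because $\theta$ has a nonzero limit and $\Psi$ is constant. Since $X$ vanishes at a vertex, $\p$ stays away from $E$ along the orbit.

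Write $w$ in terms of the two null eigenvectors $w_\pm$ of $A_0$. At $z_k$, the vectors $T_{s_k}w_\pm$ are uniformly independent, their product is constant, and their products with $\p$ are comparable to $\lambda_{s_k}$. So their norms are $\lesssim\lambda_{s_k}^{-1}$. Also $|T_{s_k}E|\asymp\lambda_{s_k}|\theta(z_k)|$, and $\theta$ is bounded on the orbit by \eqref{size}. Therefore
\[
|E\wedge w|(z_k)\lesssim|\theta(z_k)|,\qquad(E\wedge w)\p\to0,\qquad A'\p\to0 .
\]
Thus $X(z_\infty)=0$, and so $W(z_\infty)=0$. By \eqref{size}, $\theta(z_k)\to0$. Hence $A(z_\infty)$ is a rotation and $T_s(z_\infty)$ is bounded, contradicting \eqref{proper}.

\emph{The loxodromic case.} Since $q(z_k)\to0$, the direction of $\p$ approaches one of the planes $E\oplus w_\pm$. If $\delta$ were spacelike, it would be orthogonal to both $w_\pm$, contradicting Lemma~\ref{pole}. So we may write $\delta=w_-$, and $\p$ approaches $E\oplus w_+$ while staying away from $E$.

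The leaves near $z_k$ then contain a punctured neighbourhood of a point of the generator $w_+$. The metric $\bar g$ is flat on the surface of generators, and $X$ acts there as a dilation or a spiral centred at $w_+$, preserving $u$. So the moduli of $\Psi_3$, $\partial_v\Psi_4$ and $\Psi_4$, taken for $\bar g$ and $\d u$, are invariant with degrees $-1$, $-2$ and $0$. Since $W$ is continuous at the centre, $W$ has type N and $\Psi_4$ is constant on the leaves. Thus $\bar g$ is a plane wave metric and $\d\theta=0$.

Let $D$ be the set of points of $U$ near which $q\ne0$ on a dense set and $A$ has an eigenvalue with nonzero real part. By Lemma~\ref{rec}, wandering points are dense in $D$. So the preceding conclusions hold on all of $D$.

Along a leaf, $\theta$ is a constant multiple of $\ip E{\nabla\p}/\ip\delta\p$. A path of finite length in a leaf therefore ends in $D$, unless $\p\in E\oplus\delta$ at its end. Here we use that $q$ does not vanish to infinite order at the end, since $A_0\ne0$. As in Lemma~\ref{pole}, $\p$ stays away from $E\oplus\delta$, because $\theta$ is bounded. By Lemma~\ref{closedform}, the orbit of $z$ lies in a compact connected invariant set $\mathcal C\subset D$.

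The unique Weyl connection with $\nabla\theta=0$ is invariant. On $\mathcal C$ the derivative $D\varphi^s$ stretches $TM/\ell^\perp$, $\ell^\perp/\ell$ and $\ell$ by about $1$, $\lambda_s$ and $\lambda_s^2$. It has bounded shear, because $T_s$ preserves the spacelike spectral plane of $A$. So $\|T_s\|\asymp\max(\lambda_s,\lambda_s^{-1})$ on $\mathcal C$. By \eqref{proper} and connectedness, $\lambda_s\to0$ uniformly in one time direction and $\lambda_s\to\infty$ in the other. This contradicts \eqref{decay}.
\end{proof}

\section{Towards plane waves}\label{pwsec}

The goal of this section is the following statement.

\begin{proposition}\label{pw}
On every wandering open subset of $U'$, the metric $g_0$ is a plane wave.
\end{proposition}

By Proposition~\ref{rot}, $\Pi/E$ is the null line of $\ker A_0$, and $\omega$ is the product of $\p$ with a parallel generator of it. So the leaves modulo $\ell$ have Euclidean coordinates $(x,y)$ for $g_0$, with $X=\partial_x$. Since $\delta\in\ker A_0$, the function $N=\ip\delta\p/\omega$ is affine in $y$. We normalize it to be $1$ or $y$. Then \eqref{walker} becomes
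\begin{equation}\label{form}
g_0=2N^2\d u\,\bigl(\d v+a(u,y)\,\d x+H(u,v,y)\,\d u\bigr)+\d x^2+\d y^2 .
\end{equation}

By Lemma~\ref{pole}, $\p$ stays away from $\Pi$ on the sheets through $U_0$. Hence the leaves have uniform discs there, and $\log\omega$ has bounded derivatives on these discs. So \eqref{size} extends to derivatives along the leaves. A derivative $\partial_y$ contributes a factor $\omega^{-1}$, and a derivative along $\theta^\sharp$ contributes $(\omega^2|\theta|)^{-1}$. In particular $|\theta|\lesssim1$ and $|\theta^\sharp|\asymp\omega^2|\theta|\lesssim1$. Thus the generators are complete in $v$, and \eqref{form} persists along them. Let $\mathcal U$ be the open union of the sheets through $U_0$, and let $\Delta\subset U_0$ be a small compact disc transverse to the sheets.

\subsection{A volume estimate}

\begin{lemma}\label{flux}
Suppose that $\mathcal U$ has an invariant frame and that
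\begin{equation}\label{thick}
|\theta|\lesssim\omega\quad\text{on }\mathcal U.
\end{equation}
Then the sheet through almost every point of $\Delta$ meets $\Delta$ infinitely often.
\end{lemma}
\begin{proof}
The flow is proper on $\mathcal U$, so the sheets are non-compact. They are complete and have uniform discs, so they have infinite area. Their area element is comparable to $\omega^3|\theta|\,\d x\,\d v$, while the volume element of $M$ is comparable to $\omega^4\,\d x\,\d v\,\d u\,\d y$. By \eqref{thick}, the volume dominates the product of the area with $\d u\,\d y$. A set of positive measure of sheets, each meeting $\Delta$ at most $m$ times, would thus fill an infinite volume.
\end{proof}

Condition \eqref{thick} holds in each of the following cases:
\begin{itemize}
\item $\Psi=\Psi_3$, by \eqref{size};
\item $\Psi=\partial_v\Psi_4$, where we even have $|\theta|\lesssim\omega^2$;
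\item $\Psi=\Psi_4$, $N=1$ and $\partial_y^2\Psi_4\neq0$, because then $|\theta|^2\lesssim\omega^2$;
\item $\Psi=\Psi_4$ and $N=y$.
\end{itemize}
In the last case $W$ is the fourth power of a spinor, and the bound on its second derivatives gives $|W|\,|\nabla\ell|^2\lesssim1$. The derivative of $\ell$ transverse to the leaves is the part of $\delta/\ip\delta\p$ in $\ell^\perp/\ell$, that is, the gradient of $\log(N\omega)$ along the leaf. Its norm is $\gtrsim1/\omega$ when $\omega$ is small. So $|\theta|^2\lesssim\omega^2$.

\subsection{A parallel vector field}

\begin{lemma}\label{parallel}
On $U_0$ the line $\ell$ is locally spanned by a $g_0$-parallel vector field $V$.
\end{lemma}
\begin{proof}
We must show that $N=1$ and $H_{vy}=0$. In the contrary cases we construct on $\mathcal U$ an invariant frame, and an invariant function $\nu$ that is affine and non-constant along the generators. This suffices when \eqref{thick} holds. Indeed, $\nu$ bounds the coordinate $v$ of the returns of a sheet to $\Delta$. Properness of the flow then bounds $x$, which contradicts Lemma~\ref{flux}.

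Suppose that $N=y$. Then \eqref{thick} holds, and $y=|\d\log N|^{-1}$ is intrinsically defined, the gradient being taken along the leaves. So $\bar g=y^{-2}g_0$ is intrinsic as well. Write $\bar\nabla\theta=\eta\otimes\theta$, so that $\eta=\d\log f\pm H_v\,\d u$. Let $n$ be the null vector orthogonal to $X$ with $\theta(n)=1$ and $\d y(n)=0$. It determines a frame. The function $\nu=\eta(n)$ equals $\pm H_v/f$ up to terms independent of $v$, and $H_{vv}\ne0$.

Suppose that $N=1$ and $H_{vy}\neq0$. Then $H_{vv}=0$. The curvature of $\ell$ is $\pm\d H_v\wedge\d u$, and $R(\partial_x,\partial_y,\partial_x,\cdot)=0$. So one real component of $\Psi_3$ is a nonzero multiple of $H_{vy}$, and \eqref{thick} holds. We now use the intrinsic normalization $\theta=f\,\d u$ with $f=|H_{vy}|$, and define $\eta$ as before. Choose the null vector $n\perp X$ with $\theta(n)=1$ as follows.
\begin{itemize}
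\item If $f_y\neq0$, require $\eta(n)=0$.
\item If $f_y\equiv0$, the function $\eta(n)$ does not depend on the choice of $n$, and its $y$-derivative is nonzero. Require that $n$ annihilate it.
\end{itemize}
In both cases the $u$-, $x$- and $y$-components of $n$ do not depend on $v$. Let $e$ complete the frame. By the Koszul formula,
\[
\nu:=g_0(\nabla_nn,e)=g_0([e,n],n)=\pm v\,H_{vy}/f^2+(\text{terms independent of }v).\qedhere
\]
\end{proof}

We may now assume that $N=1$, $H_v=0$ and $V=\partial_v$. Then $\Psi_3$ is a nonzero multiple of $a_{yy}$. If $\Psi_3$ and $\partial_y\Psi_4$ vanish, $g_0$ is a plane wave. So if Proposition~\ref{pw} fails, we can choose $U_0$ of one of two kinds:
\begin{equation}\label{kinds}
\Psi_3\neq0,\qquad\text{or}\qquad\Psi_3\equiv0\ \text{ and }\ \partial_y\Psi_4\neq0 .
\end{equation}
In both cases $\mathcal U$ has an invariant frame determined by $X$ and the curvature. In the first case $n$ spans the second principal direction. In the second we require $n\perp X$ and that $\nabla_n\Psi_4$ be orthogonal to $\partial_y\Psi_4$ in $\mathbb C$. In both cases
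\begin{equation}\label{nonplane}
|\theta|^2\lesssim\omega\quad\text{on }\mathcal U .
\end{equation}

\subsection{Holonomy along an orbit}
We have to follow the leaves through regions where $W=0$. Let $\N$ be the space of germs, at points of $\{q>0\}$, of $g_0$-parallel null line fields $\ell\perp X$ that come, on a dense set, from collapsing pairs for which $A_0$ is a null rotation. It is a Hausdorff manifold, the projection $\N\to M$ is a local diffeomorphism, and $\mathcal U\subset\N$. By (a), over a point of $U$ there is at most one germ.

A path in $\{q>0\}$ that starts in $\N$ and is orthogonal to the transported line lifts to $\N$. Indeed, by Lemma~\ref{collapse}(2) it is followed by a dense set of nearby leaves, and hence by all nearby leaves. Since $\delta$ stays a nonzero element of $\Pi/E$, they foliate a neighbourhood of the path and $\ell$ is parallel there.

By Lemmas~\ref{rec} and~\ref{parallel}, $\ell$ is locally spanned by a parallel field $V$ over a dense subset of $U$. Where $W=0$ the same holds, because the curvature of $\ell$ consists of components of $\Psi_2$ and $\Psi_3$. So $V$ exists locally on all of $\N$, uniquely up to a constant. The foliation of $\N$ is thus transversely affine, with $\d u=g_0(V,\cdot)$.

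Call a curve in a leaf \emph{horizontal} if it is orthogonal to the vertical direction. A horizontal curve of unit $g_0$-speed has auxiliary speed $\asymp\omega$. Along it $\log\omega$ has bounded derivative, because $A$ is bounded. So the horizontal lifts of $\partial_x$ and $\partial_y$ are complete on $\N$. The universal cover of each leaf therefore fibres over the $(x,y)$-plane, with the generators as fibres.

\begin{lemma}\label{hol}
Let $U_0$ be as in \eqref{kinds}, and let $z\in U_0$ satisfy \eqref{decay}. Then arbitrarily close to $z$ there is a leaf of $\N$ containing a loop along which $V$ is multiplied by a constant $\kappa\neq1$.
\end{lemma}
\begin{proof}
We have $A_V=E\wedge\delta$, with image $\Pi$. By \eqref{harnack} and Lemma~\ref{pole}, $\p$ stays away from $\Pi$ within a fixed distance in $\N$ of the orbit of $z$. So the leaves have uniform discs there. Fix $\varepsilon$ much smaller than their radius.

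Continue $u$ along the orbit, with $u(z)=0$. Let $\gamma_s(t)$ be the null geodesic of $g$ through $\varphi^sz$ whose unit initial vector is transverse to $\ell^\perp$ and lies in the plane spanned by $\ell$ and the vertical. For small $\varrho>0$, slide the segment $\{|u|\le\varrho\}$ of $\gamma_0$ along the leaves to a segment of $\gamma_s$. This is possible as long as both halves stay in $|t|\le\varepsilon$.

Suppose that for some $\varrho$ neither half ever reaches $|t|=\varepsilon$. Along $\gamma_s$ the product $g(V,\dot\gamma_s)=\omega^2\,\d u/\d t$ is constant. Choose the constant $c$ so that $X+cV\perp\dot\gamma_s$. Modulo $\dot\gamma_s$, this is a Jacobi field of norm $\omega$, and it satisfies a linear equation with bounded coefficients. So $\omega(t)\ge\omega(0)/2$ on one of the two halves. On that half $\varrho\lesssim\varepsilon\,|\theta(\varphi^sz)|$. By \eqref{nonplane}, $\omega$ is then bounded below on the orbit, contradicting \eqref{decay}.

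Hence there are $\varrho_k\to0$ and $|s_k|\to\infty$ such that the segment exists at $z_k=\varphi^{s_k}z$ and one half reaches $|t|=\varepsilon$. We may assume that $z_k\to z_\infty$, and that the long half is always the upper one and has $u>0$. The leaf discs through the segment fill a region $R_k\subset\N$ that embeds in $M$. In a fixed vertical cylinder around $z_\infty$, it is the region between two graphs. It contains the disc $L_k$ through $z_k$ and reaches a height $\gtrsim\varepsilon$ above it. Let $u_k\in[-\varrho_k,\varrho_k]$ be the continuation of $u$ to $R_k$.

The discs $L_k$ converge to a disc $L_\infty$. Since $\omega(z_k)\to0$ and $\log\omega$ has bounded derivatives on $L_k$, we have $q=0$ on $L_\infty$. Fix a large $j$. The region $R_j$ lies in $\{q>0\}$ and contains points above $L_\infty$, so it lies entirely above $L_\infty$. For $k\gg j$, the region $R_k$ therefore contains $z_j$ and the bottom of $R_j$.

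Since $z_j\in U$, the two line fields agree at $z_j$, and hence on the connected set $R_j\cap R_k$. There $u_j=\kappa u_k+b$. The range of $u_j$ on $R_j\cap R_k$ contains a fixed interval around $0$, while $|u_k|\le\varrho_k$. So for large $k$ we have $\kappa>1$, and $u_j=u_k$ on some leaf. Follow this leaf along the orbit from time $s_j$ to time $s_k$, and close up in $R_j\cap R_k$. This is the required loop.
\end{proof}

\subsection{Proof of Proposition~\ref{pw}}
Suppose that the proposition fails.

\emph{Step 1: we may assume \eqref{thick}.} Take a loop as in Lemma~\ref{hol}. It translates $(x,y)$ by some vector $(x_0,y_0)$. On the universal cover of the leaf, $\Psi_3$ is a function of $y$, and the loop multiplies it by $\kappa^{\pm1}$. If $\Psi_3\equiv0$, the same holds for $\Psi_4$ with the factor $\kappa^{\pm2}$. So $y_0\ne0$, and somewhere on the leaf $\Psi_3\neq0$ or $\partial_y^2\Psi_4\neq0$. By Lemma~\ref{rec}, wandering points are dense near such a point. We may thus choose $U_0$ so that both \eqref{kinds} and \eqref{thick} hold.

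\emph{Step 2: invariant tori.} The frame makes the orbit space $Y=\mathcal U/X$ a Riemannian three-manifold, on which $V$ is a local Killing field. By Lemma~\ref{flux}, some generator in $Y$ is recurrent and not closed. In flow-box coordinates $\Delta\times\R$, its returns are local isometries defined for all $v$. They act on $v$ by $v\mapsto c_iv+t_i+O(1)$, with $c_i\to1$ and $|t_i|\to\infty$, and they tend to the identity on $\Delta$.

If some $c_j\neq1$, take the commutators of the $j$-th return with the later ones. These are again returns, with $c=1$, with $|t|\to\infty$, and tending to the identity on $\Delta$. So on the cover of $Y$ where $V$ is single-valued, $V$ is a complete Killing field with a recurrent orbit that is not closed. Its flow is therefore dense in a torus of isometries of dimension at least $2$.

A Killing field that commutes with $V$ and $X$, is tangent to the leaves, and is independent of $V$ and $X$, would translate $y$. By \eqref{kinds} there is none, since it would preserve $a_y$ and $\Psi_4$. So the torus has dimension $2$, and its orbits are transverse to the leaves. Hence each sheet in $\mathcal U$ is dense in a hypersurface $C\cong\R^3/\Z^2$ on which $V$ and $X$ are constant vector fields. Choose $C$ through a point $z$ satisfying \eqref{decay}.

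\emph{Step 3: a return map.} The leaf given by Lemma~\ref{hol} meets $C$. So the horizontal flow of $\partial_y$, at some time $y_0\neq0$, preserves a sheet of $C$ and multiplies $V$ by $\kappa\ne1$. The invariant frame extends continuously from this dense sheet to the image of $C$. By \eqref{proper}, the image is therefore $C$. The times with this property form a discrete group, and we let $y_0$ be a generator. We obtain a diffeomorphism $\mathcal R$ of $C$ that permutes the generators and the sheets, and multiplies $\d u$ by $\kappa^{\pm1}$.

Let $\d x$ be a constant one-form on $C$ with $\d x(X)=1$ and $\d x(V)=0$. The closed form $\mathcal R^*\d x-\d x$ vanishes on the dense sheets, so it is a constant multiple of $\d u$. The action of $\mathcal R$ on $H^1(C,\R)=\R^2$ has determinant $\pm1$, so $1$ is not an eigenvalue. Hence $\d x-c\,\d u=\d\zeta$ for a constant $c$ and a function $\zeta$. The levels of $\zeta$ are compact tori containing the generators, and $\zeta\circ\mathcal R-\zeta$ is constant.

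Pull $g_0$ back to $C\times\R$ by the horizontal flow. There $V$ is single-valued, and it is complete because its orbits lie in compact tori. Its flow is dense in a two-torus of isometries. Together with $X$, this torus acts transitively on each level $C\times\{y\}$. The return map gives an isometry that shifts $y$ by $y_0$, fixes $X$, and normalizes the torus. Replace it by its square if necessary. Let $Z$ be its second eigenvector in the Lie algebra of the torus, with $g_0(Z,V)=1$. We label $\kappa$ so that $\theta$ is a fixed multiple of $\kappa^{y/y_0}\d u$ for $y\in y_0\Z$. Then
\[
|g_0(Z,X)|\lesssim\kappa^{y/y_0},\qquad|g_0(Z,Z)|\lesssim\kappa^{2y/y_0}.
\]
Along a geodesic the products with $Z$, $V$ and $X$ are conserved. So, with a constant depending on the geodesic,
\begin{equation}\label{energy}
\dot y^2\lesssim1+\kappa^{2y/y_0}\dot u^2,\qquad\dot u\text{ constant}.
\end{equation}

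\emph{Step 4: $\omega\to0$ uniformly on $C$ as $|\zeta|\to\infty$.} Otherwise points $z_i\in C$ with $|\zeta(z_i)|\to\infty$ converge to a point where $q>0$. Let $B$ be a small convex ball for $g_0$ around this point.

Every geodesic in $B$ from $z_i$ lifts to $C\times\R$. Indeed, $\theta$ is bounded on $C$, so $\kappa^{y/y_0}|\dot u|$ is bounded at the levels $y\in y_0\Z$, and hence everywhere along the lift. By \eqref{energy}, $y$ stays bounded, and then so do the other velocities.

So $B$ lifts through each $z_i$. The induced lifts to $\N$ all coincide, because $B$ meets $U$. Hence the $z_i$ are images of points in a compact subset of $C\times y_0\Z$. This bounds $\zeta(z_i)$, a contradiction.

\emph{Step 5: a maximum principle.} On $C$ normalize $V$ to be $\theta^\sharp$. Take a level of $\zeta$ with $|\zeta|$ large, and a point of it where $|V|$ is maximal. Follow the horizontal flow of $\partial_y$ for time $\pm y_0$. Then follow that of $\partial_x$ for the fixed time that leads back to the same level of $\zeta$.

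By Step 4 the length of this path is $o(1)$. By \eqref{harnack}, the norm of the parallel continuation of $V$ changes by a factor $1+o(1)$. At the end of the path this continuation equals $\kappa^{\pm1}V$. For one choice of the sign, $|V|$ is therefore larger at the end than at the start. This contradiction proves Proposition~\ref{pw}. \qed

\section{Proof of Theorem~\ref{main}}\label{proofsec}

By Lemma~\ref{rec} and Proposition~\ref{pw}, the conclusions of Lemma~\ref{rec} hold on a dense open subset of $U'$. By continuity they hold on all of $U'$, and $\tau^2$ is constant on each component.

\begin{lemma}
We have $\tau=0$ on $U'$.
\end{lemma}
\begin{proof}
Let $D$ be a component with $\tau\neq0$, and let $V=\theta^\sharp$. Since $q$ has a zero, $D\ne M$. So a null geodesic $\gamma$ of $g$ runs in $D$ up to a boundary point $z$.

Suppose that $\gamma$ is not a generator. Then $g(V,\dot\gamma)=q\,\theta(\dot\gamma)$ is a nonzero constant. As $q$ and $\theta$ are bounded, we get $q(z)>0$ and $W(z)\neq0$.

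Suppose that $\gamma$ is a generator. Since $V$ is an affinely parametrized geodesic field of $g_0$, the form $\theta$ is a constant multiple of $g(\dot\gamma,\cdot)$ along $\gamma$. So $W(z)\ne0$, and $\theta$ has bounded derivatives near $z$. The expansion of the generators for $g$ is then bounded. It equals the derivative of $\log q$, because the leaves are totally geodesic for $g_0$. So again $q(z)>0$.

In both cases $z\in U'$, and hence $z\in D$, a contradiction.
\end{proof}

Thus $g_0$ is a plane wave on $U'$. We call a compact connected immersed hypersurface $L$ a \emph{front} if it carries parallel tractors $E$ and $\delta$, spanning an isotropic plane $\Pi$, such that:
\begin{itemize}
\item $\ip E\p=0$ and $\ip\delta\p>0$;
\item $\nabla$ is flat along $L$, with trivial holonomy on $\Pi^\perp/\Pi$;
\item $A\in\Pi\wedge\Pi^\perp$.
\end{itemize}
A front is lightlike and invariant under the flow, and $T_s$ fixes $E$ and $\delta$. On a front, $\p$ stays away from $\Pi$, with a bound that is the same for all fronts. Otherwise a short path in $L$ would reach $\ip\delta\p=0$. So fronts have uniform discs. Let $\mathcal K$ be their union.

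\begin{lemma}
We have $U'\subset\mathcal K$.
\end{lemma}
\begin{proof}
Use the splitting of $\T$ given by $g_0$. Let $E$ be the tractor of $\theta^\sharp$, and let $\delta$ be the null tractor dual to $\p$ in this splitting. The Schouten tensor is a multiple of $\theta\otimes\theta$ and is parallel along the leaves. So the three conditions hold on each leaf of $U'$.

A path of finite length in a leaf ends in $U'$, unless $\p\in\Pi$ at its end. If $\p$ came close to $\Pi$, the form $\theta=\ip E{\nabla\p}/\ip\delta\p$ would be unbounded nearby on the leaf. So the leaves are complete and have uniform discs. Since $U'\neq M$, they are compact by Lemma~\ref{closedform}.
\end{proof}

\begin{lemma}\label{positive}
On every front $q>0$.
\end{lemma}
\begin{proof}
The quotient $\p/\ip\delta\p$ gives affine coordinates $(v,x,y)$ on $L$ with unipotent holonomy. By \cite{FGH}, a compact affine manifold with unipotent holonomy is complete, and the Zariski closure $G$ of its holonomy group acts simply transitively. The kernel of the action of $G$ on $(x,y)$ consists of maps $v\mapsto v+c_0+c_1x+c_2y$ without fixed points. So it is the flow of $\partial_v$, which is central in $G$. Hence this flow preserves a Riemannian metric on $L$.

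The function $q$ is a constant multiple of $\ip\delta\p^2$. If it vanishes, then $X=\phi\,\partial_v$ for an affine function $\phi$, which is constant because $L$ is compact. So $D\varphi^s$ is bounded on $TL$. Since $T_s$ fixes $E$ and $\delta$, it is bounded too. This contradicts \eqref{proper}.
\end{proof}

\begin{lemma}
The set $\mathcal K$ is closed.
\end{lemma}
\begin{proof}
We first show that two fronts through a point $z$ coincide near $z$. Let $E$ and $E'$ be their tractors. Up to bounded factors, $T_s(z)$ is $\exp(E\wedge e_s)$ with $e_s\in\Pi^\perp$, and $|e_s|\to\infty$ by \eqref{proper}. Since $T_sE'$ is bounded, $\ip E{E'}=0$. So $E'\in\langle E,\p\rangle$, and the two fronts share a generator. Its development covers all lines of $\langle E,\p\rangle$ except $\R E$, and it avoids $\R E'$. Hence $E'\in\R E$, as claimed.

The images of the fronts are therefore embedded and pairwise disjoint. They are fronts themselves. Indeed, $A$ and $E$ determine $\Pi$ by Lemma~\ref{positive}, and a finite group of triangular matrices with positive diagonal is trivial.

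Now we follow Haefliger \cite{Ha}. Choose fronts $L_1,\dots,L_r$ whose classes span the same subspace of $H_3(M,\R)$ as those of all fronts. They meet every short vertical segment a bounded number of times. Suppose that another front $L$ meets such a segment three times between two consecutive points of $\bigcup L_i$. Go along the segment from the first of these points to the third, and return within $L$. This loop misses every $L_i$ but has positive intersection number with $L$, which is impossible.

So all fronts meet short vertical segments a bounded number of times, and thus have bounded volume. Since they have uniform discs, every sequence of fronts has a subsequence that converges smoothly to a compact immersed hypersurface. The defining conditions pass to the limit.
\end{proof}

By Lemma~\ref{nonempty}, $\mathcal K$ is not empty. Suppose that $\mathcal K\ne M$. Then a short vertical segment runs in the complement of $\mathcal K$ up to a front $L$. On this side of $L$, a thin collar meets no other front, since by compactness nearby fronts are graphs over $L$ and would cross the segment. We take the collar so thin that $q>0$ on it. As $U'\subset\mathcal K$, the collar is conformally flat.

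Hence $E$, $\delta$ and $A$ extend to parallel sections on the collar. The function $u=\ip E\p/\ip\delta\p$ is a submersion near $L$ and vanishes on $L$. Its nearby levels are compact, and they are fronts for the tractors $E-u\delta$ and $\delta$. This contradicts the choice of the collar.

Therefore $\mathcal K=M$. By Lemma~\ref{positive}, $q>0$ everywhere, so $X$ is a Killing field of the smooth metric $g/q$. This contradicts the essentiality of $X$ and completes the proof of Theorem~\ref{main}. \qed

\end{document}
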